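\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\Hext}{\mathcal H_{\mathrm{ext}}}
\newcommand{\dbar}{\overline\delta}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{Minimum $d$-degree thresholds for Hamilton $(k/2)$-cycles for every $d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every even $k\ge4$, every $1\le d\le k-1$ and all large $n\in(k/2)\mathbb N$, we show that the exact minimum $d$-degree threshold for Hamilton $(k/2)$-cycles in $k$-uniform hypergraphs is given by a family of space and parity constructions. Its density is $\max\{1/2,\,1-(1-1/k)^{k-d}\}$. H\`an, Han and Zhao had treated the range $k\ge6$, $d\ge k/2$. The main new tool is a strengthening of Feige's inequality for identically distributed variables.
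\end{abstract}
\maketitle

\section{Introduction}

Much work has gone into extending Dirac's theorem to hypergraphs; see \cite{Zhao} for a survey. A \emph{$k$-graph} $H$ is a family of $k$-element subsets, called edges, of a vertex set $V$. The degree of a set is the number of edges containing it, and $\delta_d(H)$ is the least degree of a $d$-set. Let $k=2r$ and $n=|V|=rt$. A \emph{Hamilton $(k/2)$-cycle} is a cyclically ordered partition $L_1,\dots,L_t$ of $V$ into $r$-sets such that every $L_i\cup L_{i+1}$ is an edge. We call $H$ \emph{Hamiltonian} if it has one. Let $h(n,k,d)$ be the largest $\delta_d(H)$ of a non-Hamiltonian $k$-graph on $n$ vertices.

The theorem of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS} on tight cycles gives $h(n,k,k-1)$ asymptotically. For large $n$, Garbe and Mycroft \cite{GM} found $h(n,4,3)$, and H\`an, Han and Zhao \cite{HHZ} found $h(n,k,d)$ for $k\ge6$ and $d\ge k/2$, leaving the exact value for $(k,d)=(4,2)$ open. Wang and You \cite{WY} treated related cycles, again for $d\ge k/2$. For $d<k/2$ we know of no earlier determination of $h(n,k,d)$, even asymptotically. Results on tight cycles cannot supply it, since their thresholds are larger in this range \cite{HZ}.

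If $k\mid n$, a Hamilton $(k/2)$-cycle contains a perfect matching, and the threshold for perfect matchings became known for all $d$ only recently. Alon, Frankl, Huang, R\"odl, Ruci\'nski and Sudakov \cite{AFHRRS} reduced it to a probabilistic inequality. The required sharp form of Feige's conjecture was proved in \cite{Fu,NW}, building on \cite{VT}, and exact thresholds followed in \cite{CLZ,HLWY}. A cycle needs more than a matching, because all its edges must lie in one connected piece of $H$. We show that this costs nothing asymptotically. Put
\[
\beta=1-(1-1/k)^{k-d},\qquad \theta=\max\{1/2,\beta\}.
\]
Let $\varphi(n,k,d)$ be the largest minimum $d$-degree of an $n$-vertex $k$-graph in which no two edges share exactly $0$ or $k/2$ vertices.

\begin{theorem}\label{thm:explicit}
Let $k\ge4$ be even, $1\le d\le k-1$ and $n\in(k/2)\mathbb N$. Then $h(n,k,d)=(\theta+o(1))\binom{n-d}{k-d}$. If $\beta>1/2$ and $n$ is large, then, with $n'=n-\lceil n/k\rceil+1$,
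\[
h(n,k,d)=\binom{n-d}{k-d}-\binom{n'-d}{k-d}+
\begin{cases}\varphi(n',k,d)&\text{if }k\mid n,\\0&\text{otherwise.}\end{cases}
\]
\end{theorem}

The inequality $\beta>1/2$ holds for $d$ up to about $(1-\ln2)k$. It always holds for $d=1$, and it holds for $d=2$ when $k\ge6$. Our main result, Theorem~\ref{thm:main}, gives the exact threshold in all cases.

\subsection{Lower bound constructions and main result}
Two disjoint $r$-sets are \emph{neighbours} if their union is an edge. A \emph{path} is a sequence of at least two disjoint $r$-sets in which consecutive sets are neighbours. Its first and last sets are its \emph{ends}, and its length is its number of edges. A \emph{$j$-forest} is a collection of vertex-disjoint paths of total length $j$. A theorem of Frankl and F\"uredi \cite{FF} implies (see \cite[Lemma 1.7]{HHZ}) that
\begin{equation}\label{eq:FF}
\text{an $n$-vertex $k$-graph with no $2$-forest has $O(n^{r-1})$ edges.}
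\end{equation}
The $k$-sets containing a fixed $(r+1)$-set have no $2$-forest, so $\varphi(n,k,d)=\Theta(n^{r-1-d})$ for $d<r$.

Given a partition $V=A\cup B$, the \emph{parity} of a set $S$ is that of $|S\cap A|$. A \emph{split} of a $k$-set is a partition into two $r$-sets. The two halves of an even $k$-set have equal parity, which we call the parity of the split. An even $k$-set meeting both parts has splits of both parities. A forest is \emph{uniform} if all its $r$-sets have the same parity.

\begin{construction}\label{con}
The family $\Hext(n,k)$ consists of the following $k$-graphs on $A\cup B$.
\begin{itemize}
\item[(S)] $|A|=\lceil n/k\rceil-1$. Take all $k$-sets meeting $A$ and, if $k\mid n$, any family of $k$-subsets of $B$ with no $2$-forest.
\item[(P1)] $t$ is even and $|A|$ is odd. Take all even $k$-sets and any family of odd ones with no $2$-forest.
\item[(P2)] $t$ is even and $|A|-t/2$ is odd. Take all odd $k$-sets and any family of even ones with no uniform $2$-forest.
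\item[(P3)] $t$ is odd. Let $\tau$ be the parity of $|A|-(t-1)/2$. Take all odd $k$-sets and any family of even ones that has no $3$-forest and no member with a split of parity $\tau$.
\item[(P4)] $k=4$, $|A|$ is odd and $\bigl||A|-|B|\bigr|>2$. Take all even $4$-sets and any family of odd ones, no two of which are disjoint or meet in an odd pair.
\end{itemize}
\end{construction}

The parity constructions enlarge those of \cite{HHZ}, and (P4) comes from the obstruction in \cite{GM} and \cite[Section 5]{HHZ}. We shall use the following count. If a cyclic sequence of $t$ bits has $j_0$ consecutive pairs $00$ and $j_1$ consecutive pairs $11$, then
\begin{equation}\label{eq:bits}
\text{the number of ones is }(t+j_1-j_0)/2.
\end{equation}

\begin{proposition}\label{prop:lower}
For large $n$, no member of $\Hext(n,k)$ is Hamiltonian.
\end{proposition}
\begin{proof}
Suppose $L_1,\dots,L_t$ is a Hamilton cycle. Any $j<t$ of its edges form a $j$-forest. In (S), at least $t-2|A|$ of its edges avoid $A$. This number is $2$ if $k\mid n$ and $1$ otherwise, a contradiction.

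In the other cases, record the parities of the $L_i$ as bits. The number of ones is congruent to $|A|$ modulo $2$. In (P1) the bits cannot all agree, so the cycle has two odd edges. In (P2), \eqref{eq:bits} gives $j_1-j_0\equiv2\pmod4$, so the cycle contains a uniform $2$-forest. In (P3) the number of even edges is odd and less than $3$, and by \eqref{eq:bits} the unique one is split with parity $\tau$. In (P4) the bits cannot all agree, as $|A|$ is odd and $|A|\ne|B|$. Hence there are exactly two odd edges, and they meet in an even pair. All other pairs are then odd, so $|A|-|B|=\pm2$. Each conclusion contradicts the construction.
\end{proof}

Let $\dbar=\dbar(n,k,d)$ be the largest minimum $d$-degree in $\Hext(n,k)$. Construction (S) and the nearly balanced parity constructions give $\dbar\ge(\theta-o(1))\binom{n-d}{k-d}$.

\begin{theorem}[Main Result]\label{thm:main}
Let $k\ge4$ be even, let $1\le d\le k-1$, and let $n\in(k/2)\mathbb N$ be sufficiently large. Every $n$-vertex $k$-graph $H$ with $\delta_d(H)>\dbar(n,k,d)$ has a Hamilton $(k/2)$-cycle. Thus $h(n,k,d)=\dbar(n,k,d)$.
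\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}
We work with sequences $H=H_n$, where $n\to\infty$ through multiples of $r$. A sequence is \emph{space-extremal} if there are sets $A$ with $|A|\le n/k$ that meet all but $o(n^k)$ edges. It is \emph{parity-extremal} if there are partitions with $|A|=(1/2+o(1))n$ such that $H$ differs in $o(n^k)$ sets from the family of all $k$-sets of one parity.

\begin{theorem}[Nonextremal Case]\label{thm:non}
Let $d<r$ and $\delta_d(H_n)\ge(\theta-o(1))\binom n{k-d}$. If no subsequence is space-extremal or parity-extremal, then infinitely many $H_n$ are Hamiltonian.
\end{theorem}

\begin{theorem}[Extremal Case]\label{thm:ext}
Let $d<r$ or $(k,d)=(4,2)$, and let $\delta_d(H_n)>\dbar$. If the sequence is space-extremal or parity-extremal, then infinitely many $H_n$ are Hamiltonian. In the space-extremal case it suffices that $\delta_d(H_n)$ exceeds the minimum $d$-degree of every construction \textup{(S)}.
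\end{theorem}

For $k\ge6$, $d\ge r$ and for $(k,d)=(4,3)$, the thresholds in \cite[Theorem 1.4]{HHZ} and \cite{GM} are attained by members of $\Hext(n,k)$, so Theorem~\ref{thm:main} holds. For $(k,d)=(4,2)$, \cite[Theorem 1.5]{HHZ} says that a sequence of non-Hamiltonian $4$-graphs with $\delta_2\ge(1/2-o(1))\binom n2$ has a parity-extremal subsequence. With this, Theorems~\ref{thm:non} and~\ref{thm:ext} exclude an infinite sequence of counterexamples in all remaining cases.

By averaging, space-extremal and parity-extremal sequences have minimum $d$-degree density at most $\beta+o(1)$ and $1/2+o(1)$ respectively. So the same results give the first part of Theorem~\ref{thm:explicit}. If $\beta>1/2$, then $d<r$ and the parity-extremal case does not occur, which gives the second part.

\subsection{A strengthening of Feige's inequality}
The edges outside the main connected piece of $H$ contribute to its degrees but are useless for a cycle. The next lemma shows that their presence forces a loss elsewhere.

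The case $\chi=0$ is the sharp Feige inequality \cite{Fu,NW} for identically distributed variables, and the equality statement is in \cite{CLZ}. The term $a/4$ is new. Our proof was suggested by those of Ling \cite{Ling} and of Milojevi\'c and Sudakov \cite{MS}, which lower the variables one at a time and track the conditional mean of the sum. We tilt all the variables continuously instead.

\begin{lemma}\label{lem:tail}
Let $k=2r\ge4$ and $r<m<k$. Let $X_1,\dots,X_m$ be independent, identically distributed, bounded and nonnegative, with mean $\mu\le1$ and sum $S$. Let $\omega\colon[0,\infty)^m\to[0,1]$ be measurable, nonincreasing in each coordinate, and equal to $1$ when the coordinates sum to less than $k$. Suppose that $\omega(x)\ge\chi(x_1,\dots,x_{m-r})\ge0$, and put $a=\E\chi(X_1,\dots,X_{m-r})$. Then
\[
\E\,\omega(X_1,\dots,X_m)\ge(1-1/k)^m+a/4.
\]
Moreover, $\Prb(S<k)=(1-1/k)^m$ only if $X_1$ equals $k$ with probability $1/k$ and $0$ otherwise.
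\end{lemma}

\begin{proof}
For $s\ge0$ put $\psi(s)=\E e^{s(\mu-X_1)}$ and $F(s)=\psi(s)^{-m}\,\E[\omega e^{s(m\mu-S)}]$. Thus $F(s)$ is the mean of $\omega$ when the law of each $X_i$ is reweighted by $e^{-sX_i}$. As $s\to\infty$, the reweighted variables converge to the essential infimum $x_0\le1$ of $X_1$, so $F(s)\to1$. Write $F=F(0)>0$ and $F'(0)=F\Delta$.

Let $X_i'$ be an independent copy of $X_i$, and let $\omega_i$ be the value of $\omega$ with $X_i$ replaced by $X_i'$. Differentiating and then symmetrizing in $X_i,X_i'$ gives
\[
F'(s)=\psi(s)^{-m-1}\sum_{i=1}^m\E\bigl[e^{s((m+1)\mu-S-X_i')}(X_i'-X_i)_+(\omega-\omega_i)\bigr].
\]
Each integrand is nonnegative. It vanishes unless $\omega_i<1$, in which case $S+X_i'\ge k$. Hence $\Delta\ge0$ and
\begin{equation}\label{eq:ode}
F'(s)\le F\Delta\,e^{-s(k-m-1)}\psi(s)^{-m-1}.
\end{equation}

Put $U=X_1+\dots+X_{m-r}$, $u=a/F\le1$ and $\ell=m-ru>0$. As $\chi$ is independent of the last $r$ variables,
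\[
F\Delta=\E[\chi\cdot((m-r)\mu-U)]+\E[(\omega-\chi)(m\mu-S)]\le a(m-r)+(F-a)m=F\ell.
\]
So $\Delta\le\ell$. The same independence, followed by Jensen's inequality, gives
\begin{equation}\label{eq:jensen}
F(s)\psi(s)^m=\E\bigl[\chi e^{s((m-r)\mu-U)+r\ln\psi(s)}\bigr]+\E\bigl[(\omega-\chi)e^{s(m\mu-S)}\bigr]\ge Fe^{s\Delta}\psi(s)^{ru}.
\end{equation}
Let $z(s)=F(s)/F$ and $\nu=(m+1)/\ell>1$. Then \eqref{eq:jensen} says that $\psi^\ell\ge e^{s\Delta}/z$, and \eqref{eq:ode} becomes
\[
z'z^{-\nu}\le\Delta e^{-s(\nu\Delta+k-m-1)}.
\]
If $\Delta=0$ then $F=1$. Otherwise, integrating over $s\ge0$ and using $\Delta\le\ell$, we obtain
\[
\frac{1-F^{\nu-1}}{\nu-1}\le\frac{\Delta}{\nu\Delta+k-m-1}\le\frac\ell k.
\]
Put $y_0=1/k$ and $y=y_0+u/2<1$, so that $\nu-1=ky/\ell$. In both cases $\ln(1/F)\le(\ell/k)\Lambda(y)$, where $\Lambda(y)=-\ln(1-y)/y$ is increasing. With $c=(k-m-1)/k\ge0$ we have $\ell/k=1-y-c$ and $m/k=1-y_0-c$. Also $(1-y)\Lambda(y)=1-\sum_{j\ge1}y^j/(j(j+1))$. Therefore
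\[
\ln\frac{F}{(1-1/k)^m}\ge(1-y_0)\Lambda(y_0)-(1-y)\Lambda(y)
=\sum_{j\ge1}\frac{y^j-y_0^j}{j(j+1)}\ge\sum_{j\ge1}\frac{(u/2)^j}{j2^j}=-\ln(1-u/4).
\]
Since $F(1-u/4)=F-a/4$, this is the desired inequality.

For the last statement, take $\omega=\mathbf 1_{S<k}$ and $\chi=0$. Equality forces equality in \eqref{eq:jensen}, so $S$ is almost surely constant on $\{S<k\}$. The constant must be $mx_0$. Thus almost surely $X_1=x_0$ or $X_1\ge k-(m-1)x_0$. The second alternative has probability $1/k$, because $F=(1-1/k)^m$. Now $x_0+(k-mx_0)/k\le\mu\le1$ forces $x_0=0$, and the other value must be $k$.
\end{proof}

\subsection*{Notation}
From now on $m=k-d$. Asymptotic notation refers to the sequence $H=H_n$, to whose subsequences we pass freely. \emph{Almost all} means all but a proportion $o(1)$. Averaging shows that $\delta_d(H)\ge(\theta-o(1))\binom nm$ implies $\delta_i(H)\ge(\theta-o(1))\binom n{k-i}$ for $0\le i\le d$. We use this without comment.

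\section{Nonextremal Case -- proof of Theorem~\ref{thm:non}}

Let $H$ be as in Theorem~\ref{thm:non}. We use the absorbing method of \cite{RRS}. Let $G$ be the graph on the $N=\binom nr$ sets of size $r$ in which neighbours are joined. Its density is at least $1/2-o(1)$.

A family of $r$-sets is \emph{linked} if there are constants $\ell$ and $c>0$ such that any two members, possibly equal, are joined in $G$ by at least $cN^{i-1}$ walks of some length $2\le i\le\ell$. For disjoint members almost all these walks are paths of $H$. Deleting a sufficiently small constant proportion of $V$ destroys at most half of them.

\begin{lemma}[Connecting Lemma]\label{lem:con}
After passing to a subsequence, there are a constant $0\le b<1/2$, linked families $C_0\subseteq C_1\subseteq\cdots$, and a family $C$ of size $(1-b+o(1))N$ such that
\begin{itemize}
\item[(i)] $G$ has $o(N^2)$ edges between $C$ and its complement;
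\item[(ii)] for each $\eta>0$ there is $j$ such that $C_j\subseteq C$ and $|C\setminus C_j|\le\eta N$ for large $n$;
\item[(iii)] $G[C]$ contains $\Omega(N^3)$ triangles.
\end{itemize}
\end{lemma}

\begin{lemma}[Absorbing Lemma]\label{lem:abs}
For each $\xi>0$ there are $j$ and $\lambda>0$ such that the following holds for large $n$. For every $Z\subseteq V$ with $|Z|\le\lambda n$ there is a path $P_0$ on at most $\xi n$ vertices, with ends in $C_j$ and only $o(n)$ vertices in $Z$, that has the following property. If $W\subseteq V\setminus V(P_0)$, $|W|\le\lambda n$ and $r$ divides $|W|$, then $V(P_0)\cup W$ is spanned by a path with the same ends.
\end{lemma}

\begin{lemma}[Path-cover Lemma]\label{lem:cov}
There is $\xi>0$ such that for each $0<\alpha<1$ there is $j$ with the following property. For every fixed $q\ge2$, large $n$, and $U\subseteq V$ with $|U|\ge(1-\xi)n$, all but $3\alpha n$ vertices of $U$ are covered by disjoint paths in $H[U]$, each consisting of $q$ members of $C_j$.
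\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:non}]
Take $\xi$ from Lemma~\ref{lem:cov}, and take $\lambda\le\xi/2$ from Lemma~\ref{lem:abs} applied with $\xi/2$. Let $\alpha=\lambda/10$, and let $j$ be large enough for both lemmas. Put each vertex into $Z$ independently with probability $\lambda/3$. By Azuma's inequality we may assume that $|Z|\le\lambda n/2$, and that any two disjoint members of $C_j$ are joined by $\Omega(N^{i-1})$ paths of some bounded length $i$ with inner sets in $Z$.

Find $P_0$, and apply Lemma~\ref{lem:cov} to $U=V\setminus(V(P_0)\cup Z)$ with $q$ large. This gives at most $n/q$ paths, so we can join them and $P_0$ greedily through $Z$ into one cycle. At most $\lambda n$ vertices remain. Their number is divisible by $r$, and $P_0$ absorbs them.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:con} and~\ref{lem:abs}}
Let $f\colon V^k\to\{\pm1\}$ equal $1$ exactly on the tuples that form edges. Criteria like the following appear in \cite{TZ13,TZ16}.

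\begin{fact}\label{fact:par}
Suppose that $H$ has density $1/2+o(1)$. Each of the following implies that a subsequence is parity-extremal.
\begin{itemize}
\item[(a)] There are $u\in V$ and signs $\sigma(z)$ with $f(z,X)=\sigma(z)f(u,X)$ for almost all $(z,X)$.
\item[(b)] There are a sign $\kappa$ and signs $g(S)$ with $f(S,T)=\kappa g(S)g(T)$ for almost all pairs of $r$-sets.
\end{itemize}
\end{fact}
\begin{proof}
If a symmetric $\pm1$-valued function is almost always unchanged when one particular coordinate is resampled, then it is almost constant: resample the coordinates one at a time. Under (b), this applies to $X\mapsto f(u,X)f(z,X)$ for almost all $(u,z)$, which gives (a). Under (a), it applies to $f(x_1,\dots,x_k)\prod_i\sigma(x_i)$. So $H$ is close to the family of all $k$-sets of one parity with respect to $A=\sigma^{-1}(-1)$. Its density forces $|A|=(1/2+o(1))n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:con}]
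There is a set $Y$ of $\Omega(N)$ vertices of $G$, each of degree at least $(1/2-o(1))N$. Indeed, if only $o(N)$ vertices have degree at least $N/2$, then almost all have degree $(1/2-o(1))N$. Suppose that some $S\in Y$ shares fewer than $N/10$ neighbours with each of $|Y|/3$ members of $Y$. Any two of those members then share at least $N/4$ neighbours, and we let them form $C_0$. Otherwise any two members of $Y$ are joined by $\Omega(N^3)$ walks of length four, and we put $C_0=Y$.

Obtain $C_j$ from $C_{j-1}$ by adding all sets with at least $N/j$ neighbours in $C_{j-1}$. Each $C_j$ is linked. Pass to a subsequence on which $|C_j|/N\to c_j$ for every $j$, and let $1-b=\lim c_j$. Let $C=C_{j(n)}$, where $j(n)\to\infty$ so slowly that $|C_{j(n)}|/N$ and $|C_{j(n)+1}|/N$ both tend to $1-b$. Then (i) and (ii) hold.

The degrees in $C_0$ and (i) give $b\le1/2$. If $b=1/2$, then $G$ is close to the union of two equal cliques, which Fact~\ref{fact:par}(b) excludes. If $0<b<1/2$, then $G[C]$ has density at least $(1/2-b^2)/(1-b)^2-o(1)$. This limit exceeds $1/2$, so (iii) follows by supersaturation. If $b=0$ and $G$ has $o(N^3)$ triangles, then by the removal lemma and stability for Mantel's theorem, $G$ is close to a balanced complete bipartite graph. Fact~\ref{fact:par}(b) excludes this too.
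\end{proof}

An edge is \emph{inconsistent} if some split has exactly one half in $C$. There are $o(n^k)$ such edges. A consistent edge is \emph{main} if it contains a member of $C$, and \emph{stray} otherwise. For $|D|\le d$, let $a(D)$ be the proportion of the $r$-sets containing $D$ that lie outside $C$. Suppose that $D$ lies in $o(n^{k-|D|})$ inconsistent edges. Extend $D$ to a random $r$-set and add a second random $r$-set. This shows that
\begin{equation}\label{eq:split}
\theta-o(1)\le(1-a(D))(1-b)+a(D)b,\qquad\text{and hence}\qquad a(D)\le1/2+o(1).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:abs}]
Outside a set of $o(n)$ vertices, each vertex lies in $o(n^{k-1})$ inconsistent edges; call these vertices \emph{regular}. We use reachability in the sense of \cite{LM}. Let $\kappa(u,v)$ be the probability that a random $(r-1)$-set $S$ and a random $r$-set $T$ are such that $T\in C$ and both $\{u\}\cup S\cup T$ and $\{v\}\cup S\cup T$ are edges. We claim that for some constant $c>0$ and all regular $u,v$,
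\begin{equation}\label{eq:reach}
\kappa(u,v)\ge c,\quad\text{or there are $cn$ vertices $z$ with }\kappa(u,z),\kappa(z,v)\ge c.
\end{equation}
For regular $u$, the probability that $\{u\}\cup S\cup T$ is an edge and $T\in C$ is at least $1/2-a(u)b-o(1)$. As $\Prb(T\in C)=1-b+o(1)$, regular vertices satisfy
\[
\kappa(u,z)\ge b(1-a(u)-a(z))-o(1).
\]
The average of $a(z)$ is $b+o(1)$, so $\Omega(n)$ regular vertices have $a(z)\le1/4+b/2$. Together with \eqref{eq:split}, this proves \eqref{eq:reach} if $b>0$. If $b=0$, then $\kappa(u,z)=o(1)$ means that $f(z,\cdot)=-f(u,\cdot)$ almost everywhere and that both vertices have degree density $1/2+o(1)$. A failure of \eqref{eq:reach} along a subsequence would therefore give Fact~\ref{fact:par}(a).

Fix $j$ large, using Lemma~\ref{lem:con}(ii). A \emph{switch from $v$ to $u$} is a pair of disjoint paths of length two, with ends in $C_j$, that covers $v$ but not $u$ and has the following property: its vertex set with $v$ replaced by $u$ is also spanned by two paths with the same ends. By \eqref{eq:reach} and convexity, there are $\Omega(n^{6r-1})$ switches between any two regular vertices. In the first case of \eqref{eq:reach}, one path exchanges $v$ for $u$ and the other is arbitrary. In the second, one exchanges $v$ for $z$ and the other $z$ for $u$.

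Let $X=\{x_1,\dots,x_r\}$ consist of regular vertices. Choose a triangle $L,Y,L'$ in $G[C_j]$, with $Y=\{y_1,\dots,y_r\}$, and choose disjoint switches from $y_i$ to $x_i$. The path $LL'$ and these switches form an \emph{absorber} for $X$: we can perform the switches and replace $LL'$ by $LYL'$, without changing any ends. An absorber has $s=2r+6r^2$ vertices. If $\lambda$ is small, $X$ has $\Omega(n^s)$ absorbers avoiding $Z$ and the irregular vertices.

Choose each $s$-tuple of vertices independently with probability $\rho n^{1-s}$, where $\rho$ is a small constant. With positive probability, at most $2\rho n$ tuples are chosen, $O(\rho^2n)$ pairs of them intersect, and each $X$ gets $\Omega(\rho n)$ of its absorbers. Delete intersecting tuples and those that are not among these absorbers. For $\lambda$ small in terms of $\rho$, each $X$ keeps at least $\lambda n$ absorbers.

Since $b<1/2$ and $j$ is large, every vertex $u$ lies in $\Omega(n^{k-1})$ edges $\{u\}\cup S\cup T$ with $T\in C_j$. So we can put the irregular vertices greedily into the middle sets of disjoint paths of length two with ends in $C_j$, using no other vertex of $Z$. Finally, since $C_j$ is linked, we can join all these paths and the paths of the absorbers greedily outside $Z$. The result is $P_0$.
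\end{proof}

\subsection{Proof of Lemma~\ref{lem:cov}}
We follow the duality argument of \cite{AFHRRS}, but may use only main edges. Here Lemma~\ref{lem:tail} enters.

\begin{claim}\label{clm:key}
Let $D$ be a $d$-set lying in $o(n^m)$ inconsistent edges. Let $w\colon V\to[0,\infty)$ have mean at most $1$, and suppose that all but $o(n^m)$ main edges $e\supseteq D$ have $w(e\setminus D)\ge k$. Then $a(D)=o(1)$. Moreover, for a random vertex $v$, the law of $\min\{w(v),k\}$ converges to the law with mass $1/k$ at $k$ and the rest at $0$.
\end{claim}
\begin{proof}
We may assume that $w\le k$, that the law of $w(v)$ converges, and that $a(D)\to a$. By \eqref{eq:split}, $a\le1/2$. Add $m$ independent random vertices to $D$ to form $e$. Let $U$ be the total weight of the first $r-d$ of them. Let $T$ be the set of the last $r$, and let $Z$ be their total weight.

Given $T$, a consistent edge arises only if the other half of $e$ lies on the same side of $C$ as $T$. This has probability at most $1-a+o(1)$. Hence
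\[
\Prb(e\text{ is a main edge})\le\E\min\{\Prb(U+Z\ge k\mid Z),\,1-a\}+o(1).
\]
Choose $\chi\colon\mathbb R\to[0,1]$ equal to $1$ below some threshold and $0$ above it, with $\E\chi(U)=a$. Put $\omega=1-(1-\chi(U))\mathbf 1_{U+Z\ge k}$. The expectation in the display equals $1-\E\omega$, which is at most $\beta-a/4$ by Lemma~\ref{lem:tail}.

The probability that $e$ is a stray edge is at most $ab+o(1)$. It is also at most $a^{m/(r-d)}+o(1)$ by the Kruskal--Katona theorem, because every $r$-set between $D$ and a stray edge lies outside $C$. Consequently
\[
\beta\le\theta\le\beta-a/4+a\min\{b,\,a^{r/(r-d)}\}.
\]
Suppose $a>0$. Then $b\ge1/4$ and $a\ge16^x/4$, where $x=d/k<1/2$. Now \eqref{eq:split} gives
\[
1-\theta\ge a+b(1-2a)\ge\frac14+\frac a2\ge\frac14+\frac{16^x}8>e^{x-1}\ge1-\beta,
\]
a contradiction. For the strict inequality, use $16^x\ge1+2.7x+3.8x^2$ and $e^{x-1}\le0.37(1+x+x^2)$. The difference is then at least $0.005-0.0325x+0.105x^2>0$.

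So $a=0$, and $\Prb(U+Z\ge k)\ge\beta-o(1)$. The set $[k,\infty)$ is closed, so the limiting law attains equality in Lemma~\ref{lem:tail}.
\end{proof}

\begin{claim}\label{clm:light}
There is $\xi>0$ such that for each $0<\alpha<1$ there is $\gamma>0$ for which the following holds for large $n$. If $|U|\ge(1-\xi)n$ and $w\colon U\to[0,\infty)$ has mean $\overline w$, then at least $\gamma n^k$ main edges $e\subseteq U$ satisfy $w(e)\le(1+\alpha)k\overline w$.
\end{claim}
\begin{proof}
Call such edges \emph{light}. If the claim fails, a diagonal choice gives a subsequence, together with $U$, $w$ and $\alpha=\alpha(n)$, such that $|U|=n-o(n)$, $\alpha n\to\infty$, and only $o(\alpha^dn^k)$ edges are light or inconsistent.

Let $w_0$ be the $\lceil\alpha|U|/2\rceil$-th smallest weight, so that $w_0\le2\overline w$. The mean $\mu$ of $(w-w_0)_+$ satisfies $\mu+w_0\le\overline w+\alpha w_0/2\le(1+\alpha)\overline w$. There are $\Omega(n^k)$ main edges, so not all of them are light, and thus $\mu>0$. Put $w'=(w-w_0)_+/\mu$ on $U$ and $w'=0$ elsewhere. Every main edge in $U$ that is not light has $w'(e)>k$.

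By averaging, some $d$-set $D\subseteq U$ with $w'(D)=0$ lies in $o(n^m)$ light or inconsistent edges. Claim~\ref{clm:key} therefore gives a set $A$ of size $\lfloor n/k\rfloor$ outside which almost all vertices have $w'<1$. So only $o(n^k)$ main edges avoid $A$.

Now Claim~\ref{clm:key} applies with the weights $k\mathbf 1_A$ to almost every $d$-set $D'\subseteq V\setminus A$, and gives $a(D')=o(1)$. Hence only $o(n^k)$ stray edges avoid $A$. The subsequence is space-extremal, a contradiction.
\end{proof}

We use Kahn's theorem \cite{Kahn}: in a hypergraph of fixed uniformity, if a fractional matching puts total weight $o(1)$ on the edges through each pair of vertices, then there is a matching of size at least $1-o(1)$ times its total weight.

\begin{proof}[Proof of Lemma~\ref{lem:cov}]
Take $\xi$ and $\gamma$ from Claim~\ref{clm:light}. Choose $j$ so that all but $\gamma n^k/2$ main edges have a split into two members of $C_j$. Consider the probability distributions on the edges in $U$ that have such a split, with all atoms at most $2/(\gamma n^k)$. For every $w$, one of these distributions gives $\E w(e)\le(1+\alpha)k\overline w$. By the minimax theorem, one of them covers each vertex with probability at most $(1+\alpha)k/|U|$.

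Splitting each edge and ordering the halves at random, we get a symmetric distribution on pairs of neighbours in $C_j$, with atoms $O(n^{-k})$. Let $\pi$ be its marginal, and let $L_1,\dots,L_q$ be the stationary Markov chain whose consecutive pairs have this distribution. Discard the outcomes in which some $\pi(L_i)<\alpha n^{-r}/q$; their total probability is at most $\alpha$. Every other outcome has probability $O(n^{-rq})$, so discarding those with intersecting sets costs only $o(1)$.

Give each remaining path a weight of $|U|/((1+\alpha)rq)$ times its probability. Each vertex receives weight at most $1$, and each pair receives $O(1/n)$. By Kahn's theorem, disjoint paths cover a proportion $(1-\alpha)/(1+\alpha)-o(1)\ge1-3\alpha$ of $U$.
\end{proof}

\section{The extremal case -- proof of Theorem~\ref{thm:ext}}

\subsection{Proof overview}
We follow the three steps of \cite{HHZ}. Step 0 chooses a partition $A\cup B$, Step 1 finds a small forest that overcomes the barrier, and Step 2 completes the cycle. The new difficulty is that for $d<r$ an $r$-set may have few or no neighbours. Such sets cannot serve as ends in Step 1, and we must weigh the edges they spoil against the degree they cost.

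Step 0 provides a \emph{template} $\K$, a $k$-graph in which membership depends only on $|e\cap A|$. The members of $\K\setminus H$ are \emph{missing}. There will be $O(\e^3n^k)$ of them, where $\e\to0$ and $\e^3n\to\infty$. A vertex is \emph{exceptional} if it lies in more than $\e n^{k-1}$ missing sets. An $r$-set is \emph{typical} if it lies in at most $\e n^r$ missing sets. There are $O(\e^2n)$ exceptional vertices and $O(\e^2n^r)$ atypical sets. Hence
\begin{equation}\label{eq:greedy}
\text{any $\Omega(\e n^r)$ $r$-sets include two disjoint typical ones avoiding any $O(\e^2n)$ given vertices.}
\end{equation}
The following two lemmas are proved in Section~\ref{sec:def}.

\begin{lemma}\label{lem:embed}
Let $|A|,|B|=\Omega(n)$. Let $L_1,\dots,L_t$ be a cyclically ordered partition of $V$ into $r$-sets, $o(n)$ of which are declared frozen. Suppose that
\begin{itemize}
\item $L_i\cup L_{i+1}$ belongs to $H$ if both sets are frozen, and to $\K$ otherwise;
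\item each vertex outside the frozen sets lies in $o(n^{k-1})$ missing sets;
\item each frozen set next to an unfrozen one is typical.
\end{itemize}
Then $H$ is Hamiltonian for large $n$.
\end{lemma}

\begin{lemma}\label{lem:dead}
Let $\D$ be a family of $o(n^r)$ sets of size $r$. Call its members dead and all other $r$-sets alive. Call a $k$-set clean if it has no dead subset.
\begin{itemize}
\item[(a)] If a $k$-graph has neither a path of length two with alive ends nor two disjoint clean edges, then it has $o(|\D|n^r)+O(n^{r-1})$ edges.
\item[(b)] Let $1\le j<r$, and suppose that every set $L$ with $|L|\le j$ lies in $o(n^{r-|L|})$ dead sets. Then all but $o(|\D|n^r)$ of the $k$-sets are clean or have $j+1$ vertices common to all their dead subsets.
\end{itemize}
\end{lemma}

\subsection{The space-extremal case}
Here $d<r$, since $\beta<1/2$ for $(k,d)=(4,2)$.

\medskip\noindent\textbf{Step 0.}
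Let $|A_0|\le n/k$, where $o(n^k)$ edges lie in $B_0=V\setminus A_0$. Averaging the degree condition over the $d$-subsets of $B_0$ shows that $|A_0|=n/k-o(n)$, and that almost all $k$-sets with one or two vertices in $A_0$ are edges. Let $\e\to0$ so slowly that all these relative errors are at most $\e^4$.

Let $A$ consist of the vertices lying in at least $\e n^{k-1}$ edges whose other vertices are in $B_0$, and let $B=V\setminus A$. Then $|A\triangle A_0|=O(\e^3n)$. Let $\K$ consist of the $k$-sets with one or two vertices in $A$. Each $v\in A$ lies in $\Omega(\e n^{k-1})$ edges with all other vertices in $B$. Each $v\in B$ lies in $O(\e n^{k-1})$ edges of $H[B]$. By the degrees of the $d$-subsets of $B$ containing it, each $v\in B$ therefore lies in $o(n^{k-1})$ missing sets.

\medskip\noindent\textbf{Step 1.}
Call an $r$-set in $B$ dead if fewer than $\e n^r$ of its neighbours have exactly one vertex in $A$, and let $\D$ be the family of dead sets. Each dead set lies in $\Omega(n^r)$ missing sets, so Lemma~\ref{lem:dead}(b) applies with $j=1$. A set of two vertices can be separated by a split. Hence all but $o(|\D|n^r)$ edges of $H[B]$ have a split with alive halves; call these edges \emph{usable}.

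Put $j=t-2|A|=O(\e^3n)$. If $j>0$, we claim that $H[B]$ has a $j$-forest with alive ends. Let $s=\lceil n/k\rceil-1-|A|\ge0$. Then $j=2s+2$ if $k\mid n$, and $j=2s+1$ otherwise. Comparison with (S) shows that every $d$-set $D\subseteq B$ satisfies
\[
\deg_{H[B]}(D)>\deg_{\K\setminus H}(D)+\binom{|B|-d}m-\binom{|B|-s-d}m.
\]
Summing over $D$, we find that $H[B]$ is nonempty and has $\Omega(|\D|n^r+sn^{k-1})$ edges. The same then holds for the usable edges. This settles the case $j=1$. If $s\ge1$, the maximum degree of $H[B]$ is $O(\e n^{k-1})$, so a greedy matching of usable edges has size $\Omega(s/\e)\ge j$.

It remains to consider $s=0$ and $j=2$. If there is no $2$-forest with alive ends, then Lemma~\ref{lem:dead}(a) forces $\D=\emptyset$. But then $H$ is contained in a construction (S), contrary to the degree condition. This proves the claim.

\medskip\noindent\textbf{Step 2.}
Label an $r$-set by its number of vertices in $A$. By \eqref{eq:greedy}, we can extend each end of the forest by a typical set labelled $1$. We can also put each remaining exceptional vertex of $A$ into a path labelled $010$ with typical ends. Keep these paths disjoint and freeze their sets.

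Place the paths in a cyclic sequence of $t$ positions, with at least one free position between consecutive paths. Label the free positions so that the labels alternate outside the forest, except that we insert $-j$ free pairs $11$ if $j<0$. Two paths can always be joined by one or two free positions, and the sequence closes up because $j\equiv t\pmod2$. By \eqref{eq:bits} there are exactly $|A|$ labels $1$. So the remaining vertices can be distributed according to the labels, and Lemma~\ref{lem:embed} gives a Hamilton cycle.

\subsection{The parity-extremal case}
Here $\beta\le1/2$. So either $(k,d)=(4,2)$, or $3\le d<r$.

\medskip\noindent\textbf{Step 0.}
Let $\K$ be the family of all $k$-sets of the parity $p$ to which $H$ is close. Its members are \emph{majority} sets, and the other $k$-sets are \emph{minority} sets. Move to the other part each of the $o(n)$ vertices lying in fewer than $\frac14\binom n{k-1}$ majority edges. Afterwards every vertex lies in at least $(1/4-o(1))\binom n{k-1}$ majority edges. Choose $\e\to0$ slowly.

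At most $(1/8+o(1))\binom n{k-1}$ majority sets $e\ni v$ have $e\setminus\{v\}$ inside one part. The others have $r$-subsets of both parities containing $v$. Therefore
\begin{equation}\label{eq:vertex}
\text{each vertex lies in $\Omega(n^{r-1})$ $r$-sets of either parity that each lie in $\Omega(n^r)$ majority edges.}
\end{equation}
Call an $r$-set dead if it lies in fewer than $\e n^r$ majority edges. The family $\D$ of dead sets has size $o(n^r)$.

\medskip\noindent\textbf{Step 1.}
A \emph{bridge} is a forest of minority edges with alive ends, of the form specified below.
\begin{itemize}
\item[(B1)] If $p=0$, $|A|$ is odd, $t$ is even and $r\ge3$: any $2$-forest.
\item[(B2)] If $p=1$, $t$ is even and $|A|-t/2$ is odd: a uniform $2$-forest.
\item[(B3)] If $p=1$ and $t$ is odd: one edge split with parity $\tau$, or a $3$-forest whose sets all have parity $1-\tau$. Here $\tau$ is as in (P3).
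\item[(B4)] If $p=0$, $|A|$ is odd and $r=2$: two disjoint edges, or a path of length two with an odd middle pair.
\end{itemize}
In all other cases the empty forest is a bridge.

\begin{lemma}\label{lem:bridge}
Along a subsequence, $H$ contains a bridge.
\end{lemma}
We prove this in the next subsection.

\medskip\noindent\textbf{Step 2.}
Using \eqref{eq:greedy}, extend each end of the bridge by a majority edge to a typical set. Using \eqref{eq:vertex} as well, put each remaining exceptional vertex into the middle set of a path of two majority edges with typical ends. The parity of that middle set is ours to choose. Keep the paths disjoint and freeze their sets.

Place the paths in a cyclic sequence of $t$ positions, separated by free positions. We assign parities so that all consecutive pairs outside the bridge have total parity $p$, and the number of odd positions is congruent to $|A|$.
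\begin{itemize}
\item If $p=1$, let the parities alternate outside the bridge. This is possible since the length of the bridge is congruent to $t$. The required congruence follows from \eqref{eq:bits}.
\item If $p=0$ and the bridge is empty, give every position the parity of $|A|$.
\item If $p=0$ and the bridge is one path, give all other positions the parity of its ends. There are then $1$ or $t-1$ odd positions, the latter only in (B1).
\item If $p=0$ and the bridge has two paths, join their odd ends by one or two odd positions so that the number of odd positions is odd. Make all other positions even.
\end{itemize}
Give each free position the least number of vertices of $A$ allowed by its parity. The average is then bounded away from $r/2$ from below. With the greatest numbers, it is bounded away from $r/2$ from above. Here we use that almost all positions are odd only when $r\ge3$. Changing these numbers in steps of two, we can use exactly the remaining $(1/2+o(1))n$ vertices of $A$. Lemma~\ref{lem:embed} now gives a Hamilton cycle.

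\subsection{Building a bridge}
We prove Lemma~\ref{lem:bridge}. Suppose there is no bridge. In (B1)--(B3) we have $\D\ne\emptyset$, since otherwise $H$ is contained in a construction (P1), (P2) or (P3).

\subsubsection{The case $3\le d<r$}
The \emph{type} of a $d$-set is its number of vertices in $A$. A type is \emph{deficient} if its sets have degree at most $\dbar$ in $\K$. Some type is deficient, because $\K\in\Hext(n,k)$. A $d$-set of deficient type lies in more minority edges than missing sets. Since $d<r$, each dead set lies in $\Omega(n^r)$ missing sets containing a $d$-set of any prescribed type. Summing over the $d$-sets of a deficient type, we conclude that
\begin{equation}\label{eq:many}
\text{$\Omega(|\D|n^r)$ minority edges contain a $d$-set of that type.}
\end{equation}

In (B1) this contradicts Lemma~\ref{lem:dead}(a). In (B2), apply that lemma separately to the minority edges inside $A$ and to the other minority edges. In each class all edges have splits of a common parity, so we get the same contradiction. It remains to treat (B3), where every split of parity $\tau$ of a minority edge has a dead half.

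\begin{claim}\label{clm:pairs}
Every set $L$ with $1\le|L|\le2$ lies in $o(n^{r-|L|})$ dead sets.
\end{claim}
\begin{proof}
First let $L=\{v\}$. Consider the $(r-1)$-sets $S$ for which $S\cup\{v\}$ has parity $\tau$. Colour $S$ red if $S\cup\{v\}$ is alive, and blue otherwise. By \eqref{eq:vertex} there are $\Omega(n^{r-1})$ red sets. Only $o(n^{k-1})$ minority edges through $v$ contain a red set, as the other half must be dead. Only $o(n^{k-1})$ majority edges through $v$ contain a blue set.

Let $X$ consist of a random vertex of $A$, a random vertex of $B$ and $k-4$ further random vertices. Let $z$ be one more random vertex, and put $e=X\cup\{v,z\}$. The set $X$ contains a coloured set. Given $X$, the set $e$ is a majority set with probability $1/2+o(1)$. Since $d\ge3$,
\[
1/2-o(1)\le\Prb(e\in H)\le1/2-\Prb(X\text{ contains both colours})/2+o(1).
\]
So $X$ contains both colours with probability $o(1)$. As $r\ge4$, some colour has $\Omega(n^{r-1})$ sets meeting both parts. If there were $\Omega(n^{r-1})$ blue sets, then $X$ would be the union of a red and a blue set with probability $\Omega(1)$. Hence there are $o(n^{r-1})$ blue sets. It follows that $e$ is a minority edge with probability $o(1)$, and so it is missing with probability $o(1)$. Each dead set through $v$ lies in $\Omega(n^r)$ missing sets of the form of $e$, which proves the claim for $v$.

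Now let $L=\{u,v\}$. By the first part, in almost every $k$-set containing $L$ all dead subsets contain $L$. So only $o(n^{k-2})$ minority edges containing $L$ have a split of parity $\tau$ that separates $u$ from $v$. If $u$ and $v$ lie in different parts, then every minority set containing $L$ has such a split. The degree condition then leaves only $o(n^{k-2})$ missing sets through $L$, as required.

Suppose instead that $u$ and $v$ lie in the same part, say $B$. Form $e$ from $L$, a random vertex of $A$ and a set $X$ of $k-3$ random vertices. If $e$ is a minority set and $X$ meets $B$, then $e$ has a separating split of parity $\tau$. So $e$ is a minority edge with probability $\rho+o(1)$, where $\rho=\Prb(X\subseteq A,\ e\in H)$. By the degree condition, $e$ is missing with probability at most $\rho+o(1)$.

An edge counted by $\rho$ meets both parts and thus contains a dead set. Up to an event of probability $o(1)$, this dead set contains $L$, and so avoids at least $r-1$ vertices of $X$. Replacing one of them by a random vertex of $B$ gives a majority set containing that dead set, which is missing with probability $1-o(1)$. Different positions in $X$ give disjoint events, and $|B|=(1+o(1))|A|$. Hence $e$ is missing with probability at least $(r-1)\rho-o(1)$. So $\rho=o(1)$, and the claim follows as before.
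\end{proof}

Call a minority edge \emph{usable} if it is clean or has three vertices common to all its dead subsets. By Claim~\ref{clm:pairs} and Lemma~\ref{lem:dead}(b), only $o(|\D|n^r)$ minority edges are not usable.

Any split of a usable edge can be changed into one of the same parity with alive halves. Indeed, suppose that the three common vertices lie in one half. If the other half contains a vertex in the same part as one of them, exchange these two vertices. Otherwise, exchange two of the three with any two vertices of the other half. Either way the three vertices are separated and the parity is unchanged.

Thus no usable edge has a split of parity $\tau$. Every usable edge therefore lies inside a part $X\in\{A,B\}$ whose $r$-subsets have parity $1-\tau$. By \eqref{eq:many}, each deficient type is the type of the $d$-subsets of such a part, and that part contains $\Omega(|\D|n^r)$ usable edges. If this happens for both parts, then Lemma~\ref{lem:dead}(a) gives a $2$-forest with alive ends in $A$. Adding a usable edge in $B$ gives a bridge.

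So only one type is deficient, that of the $d$-subsets of $X$. Adding to $\K$ all $k$-subsets of $X$ through a fixed vertex gives a construction (P3). Its minimum $d$-degree is at most $\dbar$, and all other types already exceed $\dbar$. Hence every $d$-set $D\subseteq X$ lies in more than
\[
\deg_{\K\setminus H}(D)+\binom{|X|-d-1}{m-1}
\]
minority edges. For $v\in X$, sum this over $D\subseteq X\setminus\{v\}$. The edges in $X$ through $v$ contribute at most the binomial coefficient for each $D$. We find that $X$ contains $\Omega(n^{k-1}+|\D|n^r)$ usable edges, and that for each $v$ one of them avoids $v$.

Take a usable edge $e_1\subseteq X$. As there is no bridge, Lemma~\ref{lem:dead}(a) shows that almost all edges in $X$ meet $e_1$. So some vertex $v$ lies in $\Omega(n^{k-1})$ edges in $X$. Take a usable edge $e_2\subseteq X$ avoiding $v$. Some $r$-set $R\subseteq X\setminus e_2$ containing $v$ has $\Omega(n^r)$ neighbours in $X\setminus e_2$, and two of these are disjoint and alive. Together with $R$ and $e_2$ they form a bridge, a contradiction.

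\subsubsection{The case $k=4$, $d=2$}
By the degree condition, almost all minority sets containing a dead pair $uv$ are edges. So $uv$ is the middle of a path of two minority edges with alive ends. Moreover, by \eqref{eq:vertex}, there are $\Omega(n^2)$ minority edges $uvxy$ in which $ux$ and $vy$ are alive and have any prescribed parities with sum $1-p$. This gives a bridge in (B2) and in (B3).

In (B4) the same remarks show that every dead pair is even, and that no two dead pairs are disjoint. Two dead pairs $uv$ and $uv'$ would give a bridge $vy,\,ux,\,v'y'$ for suitable $x,y,y'$. So there is at most one dead pair. If there is one, then every odd edge meets it: an odd edge avoiding it would be clean, and disjoint from one of the edges $uvxy$ above.

Suppose that two odd edges are disjoint or meet in an odd pair. No end of the resulting forest is dead, as the other edge would avoid that end. So the forest is a bridge. Hence the family $\F$ of odd edges satisfies the condition in (P4), and $\delta_2(H)>\dbar$ forces $\bigl||A|-|B|\bigr|\le2$.

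Each member of $\F$ meets a fixed member, and so contains one of $O(n)$ odd pairs. The members through an odd pair pairwise share a further vertex, so there are $O(n)$ of them. Thus $|\F|=O(n^2)$, and some pair in $A$ has degree at most
\[
\binom{|A|-2}2+\binom{|B|}2+O(1)=\frac{n^2}4-\frac{3n}2+O(1).
\]
On the other hand, take (P4) with no odd edges and $|A|-|B|=\sqrt n+O(1)$. Its pair degrees are $(|A|-1)(|B|-1)$, $\binom{|A|-2}2+\binom{|B|}2$ and $\binom{|A|}2+\binom{|B|-2}2$. All three equal $n^2/4-5n/4+O(\sqrt n)$. This contradicts $\delta_2(H)>\dbar$, and completes the proofs of Lemma~\ref{lem:bridge} and Theorem~\ref{thm:ext}.

\section{Deferred Proofs}\label{sec:def}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
We use the lopsided local lemma \cite{ES}, as in \cite{LS}. Let $\pi$ be a uniformly random permutation of $V$ that preserves $A$ and $B$ and fixes the vertices of the frozen sets. Consider each $i$ for which $L_i$ and $L_{i+1}$ are not both frozen. Each assignment of images to the $s\in\{r,k\}$ unfrozen vertices of $L_i\cup L_{i+1}$ that makes this set missing defines a bad event, of probability $O(n^{-s})$. Two events are adjacent if they share an argument or an image.

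Let $E$ be a bad event, and let $Q$ be the event that none of some given non-adjacent bad events occurs. Let $E'$ be any other assignment on the arguments of $E$. Compose $\pi$ with a part-preserving permutation that sends the images of $E$ to those of $E'$ and fixes all vertices not among these images. This maps $E\cap Q$ injectively into $E'\cap Q$. Hence $\Prb(E\mid Q)\le\Prb(E)$.

The bad events with a given argument have total probability $o(1)$. Those with a given image have total probability at most
\[
t\cdot o(n^{k-1})\cdot O(n^{-k})+o(n)\cdot O(n^{r-1})\cdot O(n^{-r})=o(1).
\]
By the local lemma, some $\pi$ avoids all bad events. Then $\pi(L_1),\dots,\pi(L_t)$ is a Hamilton cycle.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dead}]
(a) The alive neighbours of a dead set pairwise intersect, so there are $O(n^{r-1})$ of them. It also has only $o(n^r)$ dead neighbours. Hence $o(|\D|n^r)$ edges are not clean. The clean edges contain no $2$-forest, so \eqref{eq:FF} applies to them.

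(b) Let $\eta\to0$ slowly, and put $\eta_i=\eta^{3^{r-i}}$. Call a set $L$ with $|L|\le r$ \emph{heavy} if it lies in at least $\eta_{|L|}n^{r-|L|}$ dead sets. Call a minimal heavy set a \emph{core}. Every dead set contains a core, and every core has more than $j$ vertices. So it suffices to count the $k$-sets containing two distinct cores $L$ and $L'$.

Let $|L|=i$, $|L'|=i'$ and $|L\cap L'|=g<\min\{i,i'\}$. There are $O(|\D|n^{i-r}/\eta_i)$ choices for $L$. As $L\cap L'$ is not heavy, there are then $O(\eta_gn^{i'-g}/\eta_{i'})$ choices for $L'$. The remaining vertices can be chosen in at most $n^{k-i-i'+g}$ ways. The product is
\[
O\bigl(|\D|n^r\eta_g/(\eta_i\eta_{i'})\bigr)=O(\eta|\D|n^r).\qedhere
\]
\end{proof}

\section{Concluding Remarks}

Like the threshold in \cite{HHZ}, $\dbar(n,k,d)$ is a maximum over a family of constructions, and we do not have a closed formula for it in general. For $\beta>1/2$ the only inexplicit term is $\varphi(n',k,d)=\Theta(n^{k/2-1-d})$, which occurs when $k\mid n$. It is positive, so in this range the space barrier for perfect matchings is not extremal for cycles. This contrasts with the case $k\ge6$, $d\ge k/2$, where the two problems have the same threshold \cite{HHZ}.

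The term $\varphi$ depends on divisibility. For example, for large $n\in4\mathbb N$,
\[
h(n,4,1)=\binom{n-1}3-\binom{3n/4}3+\begin{cases}3&\text{if }16\mid n,\\1&\text{otherwise.}\end{cases}
\]
To see this, recall that $\varphi\ge1$, and let $\F$ be a $4$-graph on $n'=3n/4+1$ vertices with no $2$-forest and minimum degree at least $2$.

Suppose first that no vertex lies in all edges. Then a set $K$ of bounded size meets each edge in at least two vertices. Edges with the same two-vertex trace on $K$ form a star or a triangle outside $K$. So, after a bounded enlargement, $K$ meets each edge in at least three vertices. Two triples of $K$ that each have at least two completions outside $K$ must share exactly one vertex, and so have no common completion. Almost all vertices then have degree at most $1$, a contradiction.

Thus some vertex lies in all edges. In its link, any two intersecting triples share a pair. Each component of the link therefore has a common pair or lies on four vertices, and minimum degree $2$ forces every component to have exactly four vertices. Hence $4\mid n'-1$ and $\delta_1(\F)\le3$, with equality when all components are complete.

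It would be interesting to determine $\varphi(n,k,d)$ for $k\ge6$.

\end{document}
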